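\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\hyp}{\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)}

\title[Spin four-manifolds with boundary]{Pin(2)-equivariant stable homotopy and intersection forms of spin four-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We refine Lin's inequalities for spin cobordisms between homology $3$-spheres to the strongest one that follows from the existence of the Pin(2)-equivariant Bauer-Furuta map. For large signature, we show that KO-theory and the Adams operation $\psi^3$ determine this bound up to an error of $3$, and we compute it exactly for every Seifert (more generally, almost-rational) homology sphere with either orientation. We also improve the $10/8+4$ theorem for closed manifolds of simple type.
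\end{abstract}

\section{Introduction}

Which forms $p(-E_8)\oplus q\hyp$ occur as intersection forms of smooth spin $4$-manifolds with a given boundary? For closed manifolds, the $11/8$ conjecture predicts $q\ge 3p/2$, and Furuta \cite{Fu} proved $q\geq p+1$ for $q>0$. Writing $p=2n$, he constructed a stable Pin(2)-map $S^{nH}\to S^{qD}$ which extends the inclusion of $S^0$. Here $H$ is the quaternionic representation and $D$ is the sign representation. Such a map is called a \emph{Furuta-Mahowald class of level $(n,q)$}. After work of Minami, Schmidt \cite{Sch} and Furuta-Kametani \cite{FK}, the existence of these classes was settled.

\begin{thm}[Hopkins-Lin-Shi-Xu \cite{HLSX}]\label{HLSX}
For $n\ge2$, a Furuta-Mahowald class of level $(n,q)$ exists if and only if $q\ge q(n):=2n+c(n)$, where $c(n)=4,2,2,3,3,2,2,3$ for $n\equiv 0,1,\dots,7$ mod $8$.
\end{thm}

For cobordisms between homology spheres, Furuta-Li and Manolescu \cite{M2} extended Furuta's inequality using K-theory, and Lin \cite{L} sharpened it with the invariants $\kappa o_k$ from KO-theory. Lin's inequalities do not recover Theorem \ref{HLSX}, and the stronger of them needs a splitting hypothesis. Our starting point is the following refinement, whose proof is formal.

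\begin{thm}\label{inv}
For oriented homology spheres $Y_0,Y_1$ and $p\equiv\mu(Y_0)+\mu(Y_1)$ mod $2$, there is an integer $\kappa\pi_p(Y_0,Y_1)$ with these properties:
\begin{enumerate}
\item A smooth spin cobordism from $Y_0$ to $Y_1$ with form $p(-E_8)\oplus q\hyp$ satisfies
$$q\ge p+\kappa\pi_p(Y_0,Y_1).$$
\item $\kappa\pi_{p+p'}(Y_0,Y_2)\le\kappa\pi_p(Y_0,Y_1)+\kappa\pi_{p'}(Y_1,Y_2)$. Moreover, $\kappa\pi_p(Y_0,Y_1)$ depends only on the homology cobordism classes and is bounded for $p\ge0$.
\item The inequality in (1) implies those of \cite[Theorems 1.6 and 1.11]{L}, whenever they apply. Also, $\kappa\pi_{2n}(S^3,S^3)=c(n)$ for $n\geq2$.
\end{enumerate}
\end{thm}

By its definition, (1) is the best bound that follows from the existence of the Bauer-Furuta map. The problem is to compute it. It is governed by an obstruction in stable stems of size about $p$. Let $J$ be the fiber of $\psi^3-1$ on $2$-complete KO-theory. For large $p$, the image of the obstruction in $J$-theory defines an invariant $\kappa j_p$. This brings in the Adams operation, as proposed in \cite[Remark 1.13]{L}. Our first main result is that little is lost.

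\begin{thm}\label{Jthm}
Fix any $Y_0,Y_1$ and let $p$ be sufficiently large. For $q\equiv2$ mod $4$, the inequalities $q\ge p+\kappa\pi_p(Y_0,Y_1)$ and $q\ge p+\kappa j_p(Y_0,Y_1)$ are equivalent. In particular, $\kappa j_p\le\kappa\pi_p\le\kappa j_p+3$.
\end{thm}

Next, let $Y$ be an almost-rational (AR) homology sphere, oriented as the boundary of a negative definite plumbing. Every $\Sigma(a_1,\dots,a_r)$ is an example. Put $h=\delta(Y)+\bar\mu(Y)\ge0$, the sum of the Fr{\o}yshov and Neumann-Siebenmann invariants. Call $Y$ \emph{odd} or \emph{even} according to the number of leaves of its graded root. If $Y$ is even, then $h\ge1$. The \emph{depth} $\ell\ge0$ is also read from the graded root (Section 6.1).

\begin{thm}\label{AR}
Let $M=\pm Y$, write $2n=p+\bar\mu(M)$, and suppose $n\ge2$. Define $c(M,n)$ by the table:
\begin{center}
\begin{tabular}{|c|l|c|c|c|c|c|c|c|c|}\hline
$M$&\multicolumn{1}{r|}{$n$ mod $8$}&$0$&$1$&$2$&$3$&$4$&$5$&$6$&$7$\\ \hline
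$\pm Y$&$h=0$&$4$&$2$&$2$&$3$&$3$&$2$&$2$&$3$\\ \hline
$Y$&odd, $h=1,2$&$3$&$2^*$&$2^*$&$3^*$&$3^*$&$2^*$&$2^*$&$3^*$\\
$Y$&odd, $h\ge3$&$3$&$1$&$2^*$&$3^*$&$3^*$&$1$&$2^*$&$3^*$\\
$Y$&even, $h=1,2$&$3$&$2^*$&$1$&$2$&$3^*$&$1$&$1$&$2$\\
$Y$&even, $h\ge3$&$3$&$1$&$1$&$2$&$3^*$&$1$&$1$&$2$\\ \hline
$-Y$&odd, $h=1$&$4$&$2$&$2$&$3$&$3$&$2$&$2$&$3$\\
$-Y$&odd, $h\ge2$&$4$&$2$&$2$&$3$&$4^*$&$2$&$2$&$3$\\
$-Y$&even, $h=1$&$4$&$2$&$3^*$&$4^*$&$3$&$2$&$3^*$&$4^*$\\
$-Y$&even, $h\ge2$&$4$&$2$&$3^*$&$4^*$&$4^*$&$2$&$3^*$&$4^*$\\ \hline
\end{tabular}
\end{center}
\begin{enumerate}
\item If $M$ bounds a smooth spin manifold with form $p(-E_8)\oplus q\hyp$, then
$$q\ge p+\bar\mu(M)+c(M,n).$$
When $n\equiv4$ mod $8$ and $h\geq2$, we assume here that $n\ge2+\max(h,\ell)$.
\item For all sufficiently large $n$ this is the exact limit of the method: $\bar\mu(M)+c(M,n)$ equals $\kappa\pi_p(S^3,Y)$ if $M=Y$, and $\kappa\pi_p(Y,S^3)$ if $M=-Y$.
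\item The equality in (2) holds for every $n\ge2$ if $h=0$, or if $h=1$ and $Y$ is even. This covers all $\pm\Sigma(2,3,6k\pm1)$.
\end{enumerate}
\end{thm}

The closest earlier result is due to Hakamada \cite{Ha}. He combined Theorem \ref{HLSX} with the Floer spectra computed by Dai-Sasahira-Stoffregen \cite{DSS}, and obtained the constant $c(n)$ for $h=0$ and $c(n)-1$ for $M=Y$, $h\ge1$. The same argument gives $c(n)$ for $M=-Y$. The starred entries exceed these constants. For $-\Sigma(2,3,r)$, those in columns $2$ and $6$ already appear in \cite[Section 8.2]{L}. Some of the new bounds are attained by manifolds.

\begin{ex}\label{example}
$\Sigma(2,3,11)$ bounds a spin manifold with form $8(-E_8)\oplus q\hyp$ if and only if $q\ge11$. Also, $-\Sigma(2,3,12k-1)$ bounds one with form $6(-E_8)\oplus q\hyp$ if and only if $q\ge10$.
\end{ex}

The calculation behind column $4$ also says something about closed manifolds.

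\begin{thm}\label{closed}
Let $W$ be a closed smooth spin $4$-manifold with $b_1=0$ and form $p(-E_8)\oplus(p+3)\hyp$, where $p\equiv8$ mod $16$. Then the Seiberg-Witten invariant of each spin structure is an odd multiple of $2^{p/2-3}$, although the moduli space has expected dimension $p-4>0$.

Consequently, closed spin manifolds of simple type with $b_1=0$ satisfy $q\ge p+4$ whenever $p>0$ is divisible by $8$. In particular, they satisfy the $11/8$ conjecture when $|\sigma|\le64$.
\end{thm}

The bound $q\ge p+4$ is the one conjectured by Jones, which fails for general Furuta-Mahowald classes by Theorem \ref{HLSX}.

\begin{rmk}
We do not know whether $\kappa\pi_p=\kappa j_p$ for all large $p$, and we cannot remove the simple type hypothesis. Our proof of Theorem \ref{AR}(2) gives no explicit threshold for $n$.
\end{rmk}

Section 2 sets up the obstruction problem and contains the KO-theory calculations. In Section 3 we use the Adams operation and prove Theorem \ref{closed}. Section 4 shows that $J$-theory detects the classes we need. Theorems \ref{inv} and \ref{Jthm} are proved in Section 5, and Theorem \ref{AR} in Section 6.

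Several ideas are borrowed. The passage to Thom spectra over $B\mathrm{Pin}(2)$ and the use of the image of $J$ follow \cite{HLSX}, and Proposition \ref{degree} is close to their Chern character calculation. The Adams filtration of an Euler class was used by Stolz \cite{Sz} for $\Z/4$. Playing the Adams and Adams-Novikov filtrations against each other is an idea from \cite{BHS}. Local maps are adapted from \cite{St}.

\section{Equivariant stable maps and KO-theory}

\subsection{General theory}
Let $G=\mathrm{Pin}(2)$ and $T=S^1\subset G$, and let $\C$ be the standard representation of $T$, so that $H|_T\cong2\C$. We work with genuine equivariant spectra. Write $a_D:S^0\to S^D$, $a_H:S^0\to S^H$ and $a:S^0\to S^{\C}$ for the inclusions.

The space $BG=S(\infty H)/G$ has one cell in each dimension not congruent to $3$ mod $4$, and $S(nH)/G$ is its $(4n-2)$-skeleton. Let $P_q[m,n]$ be the Thom spectrum of $-qD$ over the pair $(S(nH)/G,S(mH)/G)$, and put $P_q[n]=P_q[0,n]$. \emph{Skeleta are always indexed by dimension in $BG$.} The map $a_D^q$ defines a class $u_q\in\pi^0(P_q[n])$, which vanishes exactly when a Furuta-Mahowald class of level $(n,q)$ exists. The Burnside ring element $[G/T]$ kills $a_D$, and $[G/T]-2$ is nilpotent on finite free complexes. So $u_q$ is $2$-primary torsion for $q>0$, and we may localize at $2$.

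For any cohomology theory $E$, the cofiber sequence $G/T_+\to S^0\to S^D$ gives an exact sequence
\begin{equation}\label{gysin}
E^q(\CP^{2n-1})\xrightarrow{\tr}E^0(P_q[n])\xrightarrow{a_D}E^0(P_{q+1}[n])\xrightarrow{\res}E^{q+1}(\CP^{2n-1}).
\end{equation}
There is a similar sequence for $P_q[m,n]$ and $\CP^{2n-1}_{2m}=\CP^{2n-1}/\CP^{2m-1}$. We have $\res\circ\tr=1+\sigma$, where $\sigma$ is the deck involution twisted by the reflection of $qD$. A class supported on one cell is a transfer from the trivial group, so $a_D$ kills it. This gives the \emph{one-cell rule}: if a class vanishes on a skeleton, then its product with $a_D$ vanishes on the skeleton with one more cell.

\begin{defi}
A \emph{witness} of level $(n,q)$ is a class $x\in\pi^{q-1}(\CP^{2n-1})$ with $\tr x=u_{q-1}$. It is \emph{extremal} if $n\ge2$ and $q=q(n)$.
\end{defi}

For $q\ge2$ we have $[S^{k\C},S^q]^T\cong\pi^{q-1}(\CP^{k-1})$, and multiplication by $a$ is restriction to $\CP^{k-2}$. Thus $a^d\mid x$ means that $x$ extends over $d$ more cells. Complete $a_D^{q-1}$ to a map from the cofiber sequence $S(nH)_+\to S^0\to S^{nH}$ to the sequence $G/T_+\wedge S^{(q-1)D}\to S^{(q-1)D}\to S^{qD}$. Either of the two missing maps yields a compatible choice of the other. Hence, up to sign, the witnesses are exactly the restrictions to $T$ of Furuta-Mahowald classes. An extremal witness is nonzero, since $u_{q(n)-1}\ne0$.

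\begin{lem}\label{skeleta}
Let $q\geq2$. (1) If $u_{q-1}$ vanishes on the $(4n-3)$-skeleton, then some witness of level $(n,q)$ satisfies $ax=0$. (2) Some witness of level $(n,q)$ is divisible by $a$ if and only if $u_q$ vanishes on the $4n$-skeleton.
\end{lem}
\begin{proof}
In (1), $u_{q-1}$ is supported on the top cell of $S(nH)/G$. So it is the transfer of a class supported on the top cell of $\CP^{2n-1}$.

For (2), the $4n$-skeleton is $(S(nH)*G)/G$. The unreduced suspension of $S(nH)*G$ is $S^{nH}$ with one free cell attached along the identity. So $u_q$ vanishes there if and only if some Furuta-Mahowald class is nonequivariantly null. That is also the condition for its restriction to $T$ to extend over $S^{(2n+1)\C}$.
\end{proof}

Besides Theorem \ref{HLSX}, we use two values of the Mahowald line of \cite{HLSX}.

\begin{thm}[{\cite[Section 2]{HLSX}}]\label{line}
For $j\ge0$, the class $u_{8j+4}$ vanishes on the $(16j+4)$-skeleton. For odd $j>0$, the class $u_{8j+3}$ vanishes on the $(16j+1)$-skeleton.
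\end{thm}

\begin{cor}\label{exist}
Let $n\geq2$. If $n\not\equiv1,4$ mod $8$, some extremal witness satisfies $ax=0$. If $n\equiv0,1$ mod $4$, some extremal witness is divisible by $a$.
\end{cor}
\begin{proof}
By the one-cell rule, $u_{8j+5}$, $u_{8j+8}$ and $u_{8j+11}$ vanish on the skeleta of dimensions $16j+5$, $16j+9$ and $16j+13$. Apply Lemma \ref{skeleta} to these classes and to those in Theorem \ref{line}.
\end{proof}

\subsection{Pin(2)-equivariant KO-theory}
We recall Schmidt's calculation \cite{Sch}, as stated in \cite[Theorems 2.13 and 2.16]{L}. The ring $RO(G)$ is generated by $D$ and two elements $A,B$. The representations $8D$, $2H$ and $H+4D$ have Bott classes. With $\gamma$ the class of $a_D$,
$$KO_G(S^{-2D})=\Z\gamma^2\oplus\bigoplus_{i\ge1}\Z/2\cdot A^i\gamma^2,\qquad KO_G(S^{2D})=\Z\,\eta(D)^2\oplus\bigoplus_{i\ge0}\Z/2\cdot A^i\gamma^2c.$$
On both groups $D$ acts as $-1$ and $B$ as $0$, and $A\eta(D)=0$. Under Bott periodicity $a_D^8=8(1-D)$ and $a_H^2=A-2B+2(1-D)$. On these groups they therefore act as $16$ and $4+A$.

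\begin{lem}\label{KO}
If $q\equiv2$ mod $4$, then for every $m$ the map $a_H$ is injective on $KO_G^0(S^{mH-qD})$, and $KO_G^{-1}(S^{mH-qD})=0$.
\end{lem}
\begin{proof}
The first claim holds because $4+A$ is injective on the two groups above. For the second we may take $m=0$. Consider the exact sequence
$$KO_G^{-1}(S^{-iD})\xrightarrow{a_D}KO_G^{-1}(S^{-(i+1)D})\to KO_T^i(pt)\xrightarrow{\tr}KO_G^0(S^{-iD}).$$
If $i\equiv0$ mod $4$, then $KO^i_T(pt)$ is torsion free and $\res\tr=2$. If $i\equiv1$ mod $4$, then $KO_T^i(pt)=0$. In both cases $a_D$ is onto. Since $4D$ is spin and $G$ has no irreducible representation of complex type, $KO_G^{-1}(S^{-4kD})$ consists of multiples of the Hopf map $\eta$. So it suffices to prove $\eta a_D^2=0$ in $KO_{G/T}$.

The same sequence for $G/T$ shows that $KO^{-1}_{G/T}(S^{-D})$ is generated by $\eta a_D$, which has order at most $2$. The transfer from $KO^0(pt)$ to this group is nonzero. Otherwise $2D$ would have a KO-Thom class, whereas $w_2(2D)\ne0$. Thus $\eta a_D$ is a transfer, and $a_D$ kills it.
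\end{proof}

The first statement below is a form of the Furuta-Kametani bound \cite{FK}.

\begin{lem}\label{nonzero}
For $j\ge1$, the image of $u_{8j+2}$ in $KO^0(P_{8j+2}[4j])$ is nonzero. If $n\equiv2,3$ mod $4$, then no extremal witness is divisible by $a$.
\end{lem}
\begin{proof}
The image is the class of $16^j\gamma^2$ in the subgroup $KO_G(S^{-2D})/(4+A)^{2j}$. If $16^j\gamma^2=(4+A)^{2j}(k\gamma^2+\tau)$ with $\tau$ torsion, then $k=1$ and $A^{2j}(\gamma^2+\tau)=0$. This is impossible.

The top cell of $P_{8j+2}[4j]$ has dimension $8j-4$, and $\pi_{8j-4}S\to\pi_{8j-4}KO=\Z$ is zero. So $u_{8j+2}$ is already nonzero on the $(16j-3)$-skeleton. By the one-cell rule, $u_{8j+1}$ is nonzero on the $(16j-4)$-skeleton and $u_{8j-2}$ is nonzero on the $(16j-8)$-skeleton. Apply Lemma \ref{skeleta}(2).
\end{proof}

\section{The Adams operation}

\subsection{Basic properties}
Let $\psi$ be the stable Adams operation $\psi^3$ on $2$-complete KO-theory. The fiber $J$ of $\psi-1$ is the $K(1)$-local sphere. For $k>0$, the group $\pi_kJ$ has order $O(k)$, and it vanishes if $k\equiv4,5,6$ mod $8$. For odd $j$ we have $\pi_{8j-1}J=\Z/16$, and $\eta$ times a generator is nonzero.

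\begin{lem}\label{onto}
If $q\equiv2$ mod $4$ and $m\le n$, then $J^{-1}(P_q[n])\to J^{-1}(P_q[m])$ is onto. Equivalently, $J^0(P_q[m,n])\to J^0(P_q[n])$ is injective.
\end{lem}
\begin{proof}
Apply Lemma \ref{KO} to the sequence $S(mH)_+\to S^0\to S^{mH}$. It gives $KO^{-1}(P_q[m])=0$, and shows that $KO^{-2}(P_q[m])$ is a quotient of $KO_G^{-2}(S^{-qD})$. So every class in $J^{-1}(P_q[m])$ is represented by an element of $KO^{-2}(P_q[m])$, and this element extends over $P_q[n]$.
\end{proof}

Let $L$ be the hyperplane bundle, $y=c_1(L)$ and $z=L+L^{-1}-2$. We identify KO-classes with the Chern characters of their complexifications when no torsion is present. On $KO^{2i}(\CP^N)$, the operation $\psi$ multiplies $y^k$ by $3^{k-i}$. So for $i\le N$, a class in $J^{2i}(\CP^N)$ has Chern character $sy^i$. We call $s$ its \emph{degree}. It is unchanged by restriction to any $\CP^{N'}$ with $N'\ge i$. For a cohomotopy class, it is given by the Hurewicz image. Write $\nu$ for the $2$-adic valuation.

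The next lemma is an instance of the divisibility argument of Bauer-Furuta \cite{BF}.

\begin{lem}\label{div}
The degree $s$ of a class in $J^{8j+2}(\CP^{8j+1})$ satisfies $\nu(s)\ge4j$.
\end{lem}
\begin{proof}
The series $\frac12\log(1+2t)$ is $2$-integral and congruent to $t+t^2$ mod $2$. Put $2t=L-1$. Then the coefficient of $(L-1)^{8j+1}$ in $y^{4j+1}$ has valuation $-4j$. But $sy^{4j+1}$ is integral in K-theory.
\end{proof}

\begin{pro}\label{degree}
For odd $j>0$, the degree $s$ of any witness of level $(4j,8j+3)$ satisfies $\nu(s)=4j-3$.
\end{pro}
\begin{proof}
Complexification identifies $KO_T^2(pt)$ with $(L-L^{-1})\Z[z]$. We have $KO_T^3(pt)=0$, and $a_H^2$ restricts to $z^2$. Hence
$$\Lambda:=KO^{8j+2}(\CP^{8j-1})=(L-L^{-1})\Z[z]/(z^{4j}),$$
and $KO_T^2(pt)\to\Lambda$ is onto. The transfer of $KO_T^2(pt)$ lies in the kernel of $a_D$ on $KO_G(S^{-2D})$. This kernel is killed by $2$, because $\gamma^3$ has infinite order. So $\tr(2\Lambda)=0$. The transfer of the witness is nonzero in KO-theory by Lemma \ref{nonzero}. Thus $sy^{4j+1}$ lies in $\Lambda$ but not in $2\Lambda$.

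Put $t=z/4=\sinh^2(y/2)$ and
$$g(t)=\frac{y^2}4=\sum_{k\ge1}\frac{(-1)^{k-1}2^{2k-1}}{k^2\binom{2k}{k}}t^k .$$
This series is $2$-integral and congruent to $t+t^2$ mod $2$. Since $g'=y/\sinh y$, we have $y^{4j+1}/(L-L^{-1})=2^{4j-1}g^{2j}g'$. Its coefficient of $z^i$ is
$$2^{4j-1-2i}\,\frac{i+1}{2j+1}\,[t^{i+1}]\,g^{2j+1}.$$
For $i=4j-1$ the valuation is at least $3-4j$, because $4\mid i+1$. For $i\le4j-3$ it is at least $5-4j$. For $i=4j-2$ it is exactly $3-4j$, because $[t^{4j-1}]g^{2j+1}\equiv\binom{2j+1}{3}$ mod $2$ is odd. Therefore $\nu(s)=4j-3$.
\end{proof}

\begin{pro}\label{five}
Let $x$ be an extremal witness with $a^2x=0$. Then $n\not\equiv1$ mod $8$. If $n\equiv5$ mod $8$, then $x$ is not divisible by $a$.
\end{pro}
\begin{proof}
Let $n=4j+1$, so $q(n)=8j+4$. As $x$ vanishes on $\CP^{8j-1}$, it comes from some $x'\in\pi^{8j+3}(\CP^{8j+1}_{8j})$. The class $\tr x'$ on $P_{8j+3}[4j,4j+1]$ maps to $u_{8j+3}$. So $u_{8j+3}$ vanishes on $P_{8j+3}[4j]$, and $j$ is odd by Theorem \ref{HLSX}.

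The classes $u_{8j+2}$ and $\tr x'$ give two components of a map from the cofiber sequence of the pair $(S(nH),S(4jH))$ to the sequence $G/T_+\wedge S^{(8j+2)D}\to S^{(8j+2)D}\to S^{(8j+3)D}$. The third component is a witness $x''$ of level $(4j,8j+3)$. Its coboundary in $\pi^{8j+3}(\CP_{8j}^{8j+1})$ is $\pm\res\tr x'$.

Now pass to $J$-theory. We have $\CP^{8j+1}_{8j}\simeq S^{16j}\vee S^{16j+2}$ and $\pi_{8j-3}J=0$. So $x'$ is an element $\alpha\in\pi_{8j-1}J=\Z/16$ on the top cell, and $\res\tr x'$ is $2\alpha$ or $0$. The next cell of $\CP^\infty$ is attached to the top cell by $\eta$. If $a\mid x$, then $\eta\alpha=0$, so $\alpha$ is even. Then $4x''$ has zero coboundary and extends over $\CP^{8j+1}$ in $J$-theory. Its degree has valuation $4j-1$ by Proposition \ref{degree}, contradicting Lemma \ref{div}.
\end{proof}

\subsection{Proof of Theorem \ref{closed}}
The Bauer-Furuta map of $W$ is a Furuta-Mahowald class of level $(4j,8j+3)$, where $j=p/8$ is odd. By \cite{BF}, the degree of its restriction to $T$ is the Seiberg-Witten invariant, up to sign. Proposition \ref{degree} gives the first claim. The expected dimension is $2p-(p+3)-1=p-4$, so $W$ does not have simple type. The remaining claims follow from Theorem \ref{HLSX}. \qed

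\section{The Adams filtration}

In this section we construct null-homotopies from calculations in $J$-theory. All spectra are localized at $2$.

\subsection{Comparison with $J$}
Let $\cdots\to S_1\to S_0=S$ be the minimal Adams tower of the sphere, and let $Q_s$ be the fiber of $S_s\to J$. We quote three results.

\begin{fact}[Adams \cite{Ad}]\label{van}
$\pi_0S_s=\Z_{(2)}$, and $\pi_kS_s=0$ for $0<k<2s-3$. As multiplication by $2$ raises filtration, it follows that for $k>0$ the exponent of $\pi_kS_s$ is at most $\max(1,2^{k/2-s+3})$.
\end{fact}

\begin{fact}[{\cite[Sections 13--15]{BHS}; see also \cite{Ch}}]\label{band}
There is a constant $C$ such that the following holds in the Adams spectral sequence of the Moore spectrum $S/2$, in stems $k\ge C$. Differentials with target in filtration $\ge k/5+C$ have length at most $C$. For $k/5+C\le s\le k/2-C$, the elements of filtration $\ge s$ in $\pi_k(S/2)$ map isomorphically onto $\pi_k(J/2)$.
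\end{fact}

\begin{fact}[The nilpotence theorem \cite{DHS}, in the form due to Hopkins-Smith; see \cite{Ma}]\label{nil}
Let $N$ be the fiber of $S\to BP$. There is a function $f(d)=o(d)$ such that $N^{\wedge f(d)}\to S\to\tau_{\le d}S$ is null.
\end{fact}

In the range of Fact \ref{band}, the map $\pi_k(S_s/2)\to\pi_k(J/2)$ is onto, and its kernel dies after a bounded number of steps down the tower. After enlarging $C$, we get:
\begin{equation}\label{ghost}
[\Sigma^kS/2,Q_s]\to[\Sigma^kS/2,Q_{s-C}]\ \text{ is zero for }\ k/5+C\le s\le k/2-C.
\end{equation}

From now on, $V$ denotes a sequence of finite spectra indexed by integers $k\to\infty$, and all conclusions are for sufficiently large $k$.

\begin{lem}\label{moore}
Suppose $V$ has cells in dimensions $k+o(k)$, and has a filtration of length $o(k)$ whose quotients are wedges of suspensions of $S/2$. If $s=k/2+o(k)$, then $[V,Q_s]\to[V,Q_{s'}]$ is zero for some $s'=k/2-o(k)$.
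\end{lem}
\begin{proof}
First lower $s$ by $o(k)$, so that \eqref{ghost} applies to every quotient. After lowering $s$ by $C$, a map $V\to Q_s$ vanishes on the first stage of the filtration and so factors through the quotient of $V$ by that stage. Repeat this $o(k)$ times.
\end{proof}

If $V$ has cells in dimensions $k+O(1)$, we call a sequence of classes in $\pi^0(V)$ \emph{steep} if its Adams filtration is at least $k/2-o(k)$. Sums and pullbacks of steep classes are steep.

\begin{lem}\label{steep}
Suppose $V$ has cells in dimensions $k+O(1)$. Every sequence of classes in $J^0(V)$ is the image of a steep one. A steep class with zero image in $J^0(V)$ is zero.
\end{lem}
\begin{proof}
Let $s=k/2-o(k)$. By Fact \ref{van} and the bound on the order of $\pi_*J$, the group $[V,Q_s]$ is killed by $2^e$ with $e=o(k)$. So each of its elements extends over $V\wedge S/2^e$, to which Lemma \ref{moore} applies. Thus $[V,Q_s]\to[V,Q_{s'}]$ is zero for some $s'=k/2-o(k)$. The same holds for $\Sigma^{-1}V$. Both claims follow from the fiber sequences $Q_s\to S_s\to J$.
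\end{proof}

\subsection{Powers of the Euler class}
Since $a_D^3$ vanishes in cohomology, $u_q$ has filtration at least $\lfloor q/3\rfloor$. We need more.

\begin{lem}\label{filt}
For $n\le q$, the class $u_q\in\pi^0(P_q[n])$ has Adams filtration at least $q/2-o(q)$.
\end{lem}
\begin{proof}
Let $e\in BP^2(BG)$ be the Euler class of $D\otimes\C$, and let $e'$ be the transfer of the Euler class of $L$. Then $ee'=0$, since $e$ restricts to zero on $BT$. Both classes reduce to the generator of $H^2(BG;\mathbb F_2)$; for $e'$ this follows from the Gysin sequence and $H^3(BG;\mathbb F_2)=0$. As $H^*(BP;\mathbb F_2)$ is cyclic over the Steenrod algebra, $e-e'$ has positive Adams filtration. Hence $e^k=e(e-e')^{k-1}$ has filtration at least $k-1$. Under the Thom isomorphism, $e^k$ is the image of $u_{2k}$ in $BP$-theory.

Let $I$ be the fiber of $S\to H\mathbb F_2$. For an upward closed set $U\subset\mathbb N^2$, let $F_U$ be the homotopy colimit of $N^{\wedge i}\wedge I^{\wedge t}$ over $(i,t)\in U$. The pairings of Adams towers give maps $F_U\wedge F_{U'}\to F_{U+U'}$ over $S$. For $U(f,s)=\{i\ge f\text{ or }t\ge s\}$, the spectrum $F_{U(f,s)}$ is the fiber of $S\to S/N^{\wedge f}\wedge S/I^{\wedge s}$.

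We have just shown that $u_{2k}$ lifts to $F_{U(1,k-1)}$. For $f\le r$, a sum of $r$ elements of $U(1,k-1)$ lies in $U(f,s)$ with $s=(k-1)(r-f)$. So $u_{2kr}=u_{2k}^r$ lifts to $F_{U(f,s)}$. Equivalently, its image in $S/I^{\wedge s}$ lifts to $N^{\wedge f}\wedge S/I^{\wedge s}$.

Fix $k$, let $r=\lfloor q/2k\rfloor$, and let $d=O(r)$ bound the dimension of $P_{2kr}[n]$. Take $f=f(d)=o(r)$. By Fact \ref{nil}, the map $P_{2kr}[n]\to S/I^{\wedge s}$ becomes null in $\tau_{\le d}S\wedge S/I^{\wedge s}$. It is then null for reasons of dimension. So $u_{2kr}$, and hence $u_q$, has filtration at least $(k-1)(r-o(r))$. Since $k$ is arbitrary, the lemma follows.
\end{proof}

\begin{pro}\label{window}
Let $m\le n$ both be $q/2+O(1)$, with $m\le q/2-4$. For large $q$, the class $u_q\in\pi^0(P_q[n])$ is the image of a steep class $w\in\pi^0(P_q[m,n])$.
\end{pro}
\begin{proof}
Choose $q'\equiv2$ mod $4$ with $q-4\le q'<q$. By Lemma \ref{filt}, $u_{q'-3}$ lifts to a map $P_{q'-3}[n]\to S_s$ with $s=q/2-o(q)$. Choose $m'\le m$ with $m'=q/2-o(q)$ and $\dim P_{q'-3}[m']<2s-3$. By Fact \ref{van}, the restriction of the lift to $P_{q'-3}[m']$ is a class in $H^0(-;\Z_{(2)})$. Multiplication by $a_D^3$ kills it, because $BG$ has no $3$-cell and so the twisted Euler class of $3D$ is zero. Thus $u_{q'}$ comes from a map $w':P_{q'}[m',n]\to S_s$.

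Since $q'\ge2m+4$, Theorem \ref{HLSX} shows that $u_{q'}$ vanishes on $P_{q'}[m]$. By Lemma \ref{onto}, the image of $w'$ in $J^0(P_{q'}[m',m])$ is zero. So the restriction of $w'$ to $P_{q'}[m',m]$ lifts to $Q_s$.

Let $R$ be the fiber of $[G/T]:S^0\to S^0$. Its underlying spectrum is $\Sigma^{-1}S/2$, and $a_D$ factors as $S^{-D}\to R\to S^0$. Smashing with $R$ before taking orbits gives spectra $P'[\cdot,\cdot]$ and maps $P_{q'+1}\to P'\to P_{q'}$. The spectrum $P'[m',m]$ is built from $3(m-m')=o(q)$ Moore spectra in dimensions $q-o(q)$. By Lemma \ref{moore}, the pullback of $w'$ to it vanishes in $S_{s'}$ for some $s'=q/2-o(q)$. So the pullback of $w'$ to $P'[m',n]$ comes from a map $P'[m,n]\to S_{s'}$. Pull this back to $P_q[m,n]$.
\end{proof}

\begin{pro}\label{witness}
Fix $d$. For all large $j$, there is a witness $x$ of level $(4j+1,8j+4)$ with $a^3x=0$ and $a^d\mid x$.
\end{pro}
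\begin{proof}
Let $m=4j-6$, and take $w\in\pi^0(P_{8j-2}[m,4j+1])$ from Proposition \ref{window}. Then $v=a_D^5w$ is steep and maps to $u_{8j+3}$. We first solve $\tr x=v$ in $J$-theory.

By Theorem \ref{HLSX} and Lemma \ref{onto}, the $J$-image of $w$ vanishes on $P_{8j-2}[m,4j-2]$. By the one-cell rule, that of $v$ vanishes on the $(16j-3)$-skeleton. So on $P_{8j+3}[m,4j]$ it is the transfer of a class $x_0$ supported on the top cell of $\CP^{8j-1}_{2m}$. By the cofiber sequence behind \eqref{gysin}, the obstruction to extending $x_0$ to a class $x\in J^{8j+3}(\CP_{2m}^{8j+1})$ with $\tr x=v$ lies in $J^0(P_{8j+4}[4j,4j+1])$. This group is zero, since the cells have dimensions $8j-4$, $8j-3$, $8j-2$. So $x$ exists, and it vanishes on $\CP_{2m}^{8j-2}$.

Next we extend $x$. Each $\CP^{2i}_{2i-1}$ is a suspended cone on $\eta$, whose KO-groups are $\Z$ in even degrees and $0$ in odd degrees. The spectrum $\CP_{2m}^{8j+1}$ consists of such pairs, a bottom cell and a top cell. It follows that its group $KO^{8j+3}$ is zero and its group $KO^{8j+2}$ is torsion free. Thus $J^{8j+3}$ is the cokernel of $\psi-1$ on $KO^{8j+2}$. Our class $x$ is represented by some $\xi$ in the subgroup $\Lambda'=KO^{8j+2}(\CP_{8j-1}^{8j+1})$ of classes whose Chern character vanishes below $y^{8j-1}$. This subgroup has basis
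$$e_1=(L-L^{-1})z^{4j-1}=2y^{8j-1}+\tfrac{4j+1}{6}y^{8j+1},\qquad e_2=y^{8j+1}.$$
We have $\psi e_1=3^{4j-2}(e_1+\frac{4(4j+1)}3e_2)$ and $\psi e_2=3^{4j}e_2$. Hence $(\psi-1)\Lambda'\subset4\Lambda'$.

The involution $\sigma$ fixes $\xi$, since $y\mapsto-y$ and the reflection of $(8j+3)D$ each contribute a sign. As $v$ is a multiple of $a_D$, we get $2x=\res\tr x=\res v=0$. So $2\xi=(\psi-1)\xi'$ for some $\xi'$. No power $y^i$ with $i\ge2m$ is fixed by $\psi$, so $\xi'\in\Lambda'$. Therefore $\xi\in2\Lambda'$. The obstruction to extending $\xi$ over $\CP_{8j-1}^{8j+2}$ lies in $\pi_{8j+1}KO=\Z/2$, so it vanishes. The subsequent pairs of cells give no obstruction. Hence $x$ comes from a class in $J^{8j+3}(\CP_{8j-1}^{8j+1+d})$.

By Lemma \ref{steep}, this class is the image of a steep class $\tilde x$. On $P_{8j+3}[m,4j+1]$, the difference $\tr\tilde x-v$ is steep with zero $J$-image, so it is zero. Thus $\tilde x$ gives a witness which vanishes on $\CP^{8j-2}$ and extends over $\CP^{8j+1+d}$.
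\end{proof}

\section{Numerical invariants}

Let $S(Y)$ be the Seiberg-Witten Floer spectrum of a homology sphere $Y$ \cite{M1,M2}; see \cite[Section 4]{L}. It is a formal desuspension of a finite $G$-complex whose $T$-fixed set is a sphere $S^{sD}$, with free action elsewhere. After a shift by $\frac{\mu(Y)}2H$, it is a finite $G$-spectrum. The inclusion of the fixed sphere identifies its smash product with $S^{\infty H}$ as $S^{\infty H}$.

Given two spectra with such identifications, call a map $f:X\to\Sigma^{qD}X'$ \emph{local} if $S^{\infty H}\wedge f=a_D^q$. The group $\pi_0^G(S^{qD})$ injects into $\pi^G_0(S^{\infty H}\wedge S^{qD})$, by connectivity of the homotopy orbits. So local maps $S^{nH}\to S^{qD}$ are just Furuta-Mahowald classes. By compactness, every such finite $X$ admits local maps $S^{-bH}\to X\to S^{bH}$ for large $b$.

\begin{defi}
$p+\kappa\pi_p(Y_0,Y_1)$ is the least $q\ge0$ for which there is a local map $\Sigma^{\frac p2H}S(Y_0)\to\Sigma^{qD}S(Y_1)$.
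\end{defi}

\begin{proof}[Proof of Theorem \ref{inv}]
After surgery on loops, a cobordism has $b_1=0$. Its Bauer-Furuta map is then an admissible map $\Sigma^{\frac p2H}S(Y_0)\to\Sigma^{qD}S(Y_1)$ \cite[Theorem 4.10]{L}. On the fixed spheres it is homotopic to the standard inclusion, after a reflection of $D$ if $q=0$ \cite[Lemma 5.4]{L}. So it is local, which proves (1).

Local maps compose. This gives the inequality in (2), and then invariance follows from (1) with $p=q=0$. Finiteness and boundedness follow from the local maps to and from spheres, together with Theorem \ref{HLSX}.

After enough suspensions by $H$, a local map commutes with the inclusions of the fixed spheres. The resulting square of $KO_G$-groups is all that Lin's proofs use about the cobordism \cite[Sections 6 and 7]{L}. This proves the first part of (3). The second part is Theorem \ref{HLSX}.
\end{proof}

Let $X_p$ be the smash product of $\Sigma^{\frac p2H}S(Y_0)$ with the Spanier-Whitehead dual of $S(Y_1)$. Choose $p_1$, $b$ and local maps $S^0\to X_{p_1}\to S^{bH}$ with composite $a_H^b$. For $p=p_1+2k$ with $k\geq0$, we get local maps $S^0\to S^{kH}\to X_p\to S^{(k+b)H}$. The fiber $Z_p$ of $S^0\to X_p$ is a finite free $G$-spectrum. For large $p$ it does not depend on the choices, since the local map $S^0\to X_p$ is then unique.

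Let $V_{p,q}$ be the homotopy orbit spectrum of $Z_p\wedge S^{-qD}$. Taking fibers factors the inclusion of skeleta as
\begin{equation}\label{sandwich}
P_q[k]\to V_{p,q}\to P_q[k+b].
\end{equation}
A local map $X_p\to S^{qD}$ is an extension of $a_D^q$ over $X_p$. So $q\ge p+\kappa\pi_p$ if and only if $u_q$ vanishes in $\pi^0(V_{p,q})$.

\begin{defi}
For large $p$, let $p+\kappa j_p(Y_0,Y_1)$ be the least $q$ such that $u_q$ vanishes in $J^0(V_{p,q})$.
\end{defi}

\begin{proof}[Proof of Theorem \ref{Jthm}]
Let $q\equiv2$ mod $4$, and suppose that $u_q$ vanishes in $J^0(V)$, where $V=V_{p,q}$. We must show that it vanishes in $\pi^0(V)$. By \eqref{sandwich} and Lemma \ref{nonzero}, we have $q\ge2k-O(1)$. If $q\ge2(k+b)+4$, Theorem \ref{HLSX} finishes the proof. So assume $q=2k+O(1)$.

Choose $m=q/2-O(1)$ with $m\le\min(k,q/2-4)$. The cofiber of $S^{kH}\to X_p$ is the suspension by $kH$ of a fixed finite free spectrum. Hence $V/P_q[m]$ has cells in dimensions $q+O(1)$. Pull back the class of Proposition \ref{window} along $V/P_q[m]\to P_q[m,k+b]$. This gives a steep class $w$ that maps to $u_q\in\pi^0(V)$.

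By Lemma \ref{onto}, every class in $J^{-1}(P_q[m])$ extends over $P_q[k+b]$, and therefore over $V$. So $J^0(V/P_q[m])\to J^0(V)$ is injective, and $w$ has zero image in $J$-theory. By Lemma \ref{steep}, $w=0$ for large $p$.
\end{proof}

\section{Examples and explicit bounds}

\subsection{Almost-rational homology spheres}
Let $Y$ be an AR homology sphere, and draw its graded root symmetrically in the plane. The highest leaf has grading $2\delta$, and the highest vertex on the axis has grading $-2\bar\mu$ \cite{DM}. Start at the axis and move to one side. Write the gradings of the successive leaves as $2(k_i-\bar\mu)$ for $0\le i\le r$, and those of the angles between them as $2(l_i-\bar\mu)$. Then $l_i<k_{i-1},k_i$ and $\max k_i=h$. If $Y$ is odd, the first leaf lies on the axis and $k_0=0$. If $Y$ is even, then $k_0>0$. Define the depth by $\ell=\max(0,-l_1,\dots,-l_r)$.

Let $\mathcal A$ be the homotopy colimit of the standard inclusions
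$$S^{k_0\C}\leftarrow S^{l_1\C}\to S^{k_1\C}\leftarrow\cdots\to S^{k_r\C},$$
and let $i$ be the composite $S^0\to S^{k_0\C}\to\mathcal A$. The description of the lattice spectrum in \cite{DSS} can be stated as follows.

\begin{thm}[{Dai-Sasahira-Stoffregen \cite[Theorem 1.2 and Section 6]{DSS}}]
The spectrum $X=\Sigma^{\frac{\bar\mu(Y)}2H}S(Y)$ is the homotopy pushout of
$$S^0\longleftarrow G/T_+\xrightarrow{\ G_+\wedge_Ti\ }G_+\wedge_T\mathcal A.$$
\end{thm}

Collapsing $G_+\wedge_T\mathcal A$ gives local maps $S^0\to X\to S^D$, as used in \cite{Ha}. A filling of $Y$ gives a local map $S^{nH}\to\Sigma^{qD}X$. A filling of $-Y$ is a cobordism from $Y$ to $S^3$, and gives a local map $\Sigma^{nH}X\to S^{qD}$. In both cases $2n=p+\bar\mu(M)$. Let $q_+(n)$ and $q_-(n)$ be the least $q$ for which these two kinds of maps exist. We view witnesses as $T$-maps $S^{2n\C}\to S^q$.

\begin{lem}\label{reduce}
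Let $n\ge2$. If some extremal witness satisfies $i\circ x=0$, then $q_+(n)=q(n)-1$; otherwise $q_+(n)=q(n)$. If some extremal witness extends over $\Sigma^{2n\C}\mathcal A$, then $q_-(n)=q(n)$; otherwise $q_-(n)=q(n)+1$.
\end{lem}
\begin{proof}
The maps $S^0\to X\to S^D$ show that only these values can occur. Let $q=q(n)$, and let $f$ be a Furuta-Mahowald class of level $(n,q)$ with witness $x$.

Use the cofiber sequence $G_+\wedge_T\mathcal A\to X\to S^D$ and the Wirthm\"uller isomorphism. They show that $f$ lifts to $\Sigma^{(q-1)D}X$ exactly when $i\circ x=0$. Any lift is local. Indeed, $\pi_0^T(S^{\infty H}\wedge S^{q-1})=0$, so $a_D$ is injective on $\pi_0^G(S^{\infty H}\wedge S^{(q-1)D})$. Conversely, every local map to $\Sigma^{(q-1)D}X$ is a lift of some $f$.

By the pushout and adjunction, $f$ extends over $\Sigma^{nH}X$ exactly when $x$ extends over $\Sigma^{2n\C}\mathcal A$. Such extensions are precisely the local maps.
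\end{proof}

\begin{lem}\label{rules}
For a witness $x$, the following hold.
\begin{enumerate}
\item[(a)] If $i\circ x=0$, then $a^hx=0$. If in addition $Y$ is odd, then $a\mid x$.
\item[(b)] We have $i\circ x=0$ if $Y$ is even and $ax=0$, or if $a^hx=0$ and $a^\ell\mid x$.
\item[(c)] If $x$ extends over $\Sigma^{2n\C}\mathcal A$ and $Y$ is even, then $a\mid x$.
\item[(d)] The witness extends if $a^h\mid x$, or if $Y$ is odd and $ax=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The inclusions define a map $\mathcal A\to S^{h\C}$ whose composite with $i$ is $a^h$. This gives the first halves of (a) and (d). If $Y$ is even, then $i$ factors through $a$. This gives (c) and the first half of (b).

If $Y$ is odd, then $l_1<0$ or $\mathcal A=S^0$. So the map from $S^0$ to the cofiber of $a:S^{-\C}\to S^0$ factors through $i$. This gives the second halves of (a) and (d).

Finally, $S^{-\ell\C}$ maps compatibly to all the spheres in the diagram. So the composite $S^{-\ell\C}\to S^0\to\mathcal A$ factors through the inclusion of $S^{-\ell\C}$ into a highest sphere $S^{h\C}$. This gives the second half of (b).
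\end{proof}

\subsection{Explicit bounds}
\begin{proof}[Proof of Theorem \ref{AR}]
We determine $q_\pm(n)$ from Lemmas \ref{reduce} and \ref{rules}. Below, $x$ denotes an extremal witness. If $h=0$, then $q_\pm(n)=q(n)$ by (a) and (d), since $x\ne0$. Assume $h\ge1$.

\emph{Case $n\equiv2,3$ mod $4$.} Some $x$ satisfies $ax=0$ (Corollary \ref{exist}), and none is divisible by $a$ (Lemma \ref{nonzero}). So $q_\pm(n)=q(n)$ if $Y$ is odd, and $q_\pm(n)=q(n)\mp1$ if $Y$ is even.

\emph{Case $n\equiv4$ mod $8$.} Every $x\in\pi^{2n+2}(\CP^{2n-1})$ has a degree $s$ with $\nu(s)=n-3$, by Proposition \ref{degree}. If $n\ge h+2$, its restriction to $\CP^{2n-1-h}$ still has this degree. So $a^hx\ne0$ and $q_+(n)=q(n)$. If $h=1$, Corollary \ref{exist} and (d) give $q_-(n)=q(n)$.

Suppose that $h\ge2$ and $n\ge\ell+2$. An extension of $x$ would give compatible classes on all the spaces $\CP^{2n-1+k_i}$ and $\CP^{2n-1+l_i}$. These spaces all contain $\CP^{n+1}$, so the classes all have degree $s$. One of the spaces contains $\CP^{2n+1}$, so $\nu(s)\ge n$ by Lemma \ref{div}. This is a contradiction, and so $q_-(n)=q(n)+1$.

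\emph{Case $n\equiv0$ mod $8$.} For large $n$, apply Proposition \ref{witness} with $j=n/4$ and $d=\max(h,\ell)$, and restrict the witness to $\CP^{2n-1}$. The result is an extremal witness with $ax=0$ and $a^d\mid x$. So $q_+(n)=q(n)-1$ and $q_-(n)=q(n)$.

\emph{Case $n\equiv1$ mod $4$.} For large $n$, Proposition \ref{witness} gives $q_-(n)=q(n)$, and it gives $q_+(n)=q(n)-1$ if $h\ge3$. Let $h\le2$. If $n\equiv1$ mod $8$, or if $Y$ is odd, then Proposition \ref{five} and (a) give $q_+(n)=q(n)$ for every $n\geq2$ in this case. If $n\equiv5$ mod $8$ and $Y$ is even, then Corollary \ref{exist} and (b) give $q_+(n)=q(n)-1$.

These values agree with the table, which proves (2). Proposition \ref{witness} was used only to show that the smaller value in Lemma \ref{reduce} is attained. So the lower bounds hold in the range stated in (1). If $h=1$ and $Y$ is even, Corollary \ref{exist} replaces each use of that proposition, by (b) and (d). This proves the equality in (3). Finally, $\Sigma(2,3,12k+1)$ and $\Sigma(2,3,12k+5)$ have $h=0$, while $\Sigma(2,3,12k-1)$ and $\Sigma(2,3,12k-5)$ are even with $h=1$.
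\end{proof}

\begin{proof}[Proof of Example \ref{example}]
Here $\bar\mu=0$, so the lower bounds are entries in columns $4$ and $3$ of the table. The sphere $\Sigma(2,3,11)$ bounds a spin manifold with form $2(-E_8)\oplus2\hyp$, and $-\Sigma(2,3,12k-1)$ bounds one with form $\hyp$; see \cite[Section 8.2]{L}. Take connected sums with three K3 surfaces and with copies of $S^2\times S^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} J. F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. 62 (1966).
\bibitem{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg-Witten invariants: I}, Invent. Math. 155 (2004).
\bibitem{BHS} R. Burklund, J. Hahn and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023); arXiv:1910.14116.
\bibitem{Ch} K. Chang, \emph{A $v_1$-banded vanishing line for the mod 2 Moore spectrum}, arXiv:2009.02834.
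\bibitem{DM} I. Dai and C. Manolescu, \emph{Involutive Heegaard Floer homology and plumbed three-manifolds}, J. Inst. Math. Jussieu 18 (2019).
\bibitem{DSS} I. Dai, H. Sasahira and M. Stoffregen, \emph{Lattice homology and Seiberg-Witten Floer spectra}, arXiv:2309.01253.
\bibitem{DHS} E. Devinatz, M. Hopkins and J. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988).
\bibitem{Fu} M. Furuta, \emph{Monopole equation and the $11/8$-conjecture}, Math. Res. Lett. 8 (2001).
\bibitem{FK} M. Furuta and Y. Kametani, \emph{The Seiberg-Witten equations and equivariant $e$-invariants}, preprint UTMS 2001-10.
\bibitem{Ha} E. Hakamada, \emph{On intersection forms of spin 4-manifolds with AR homology sphere boundary}, arXiv:2609.35931.
\bibitem{HLSX} M. Hopkins, J. Lin, X. D. Shi and Z. Xu, \emph{Intersection forms of spin 4-manifolds and the Pin(2)-equivariant Mahowald invariant}, Comm. Amer. Math. Soc. 2 (2022); arXiv:1812.04052.
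\bibitem{L} J. Lin, \emph{Pin(2)-equivariant KO-theory and intersection forms of spin four-manifolds}, Algebr. Geom. Topol. 15 (2015).
\bibitem{M1} C. Manolescu, \emph{Seiberg-Witten-Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003).
\bibitem{M2} C. Manolescu, \emph{On the intersection forms of spin four-manifolds with boundary}, Math. Ann. 359 (2014).
\bibitem{Ma} A. Mathew, \emph{Examples of descent up to nilpotence}, arXiv:1701.01528.
\bibitem{Sch} B. Schmidt, \emph{Spin 4-manifolds and Pin(2)-equivariant homotopy theory}, Ph.D. thesis, Universit\"at Bielefeld, 2003.
\bibitem{St} M. Stoffregen, \emph{Manolescu invariants of connected sums}, arXiv:1510.01286.
\bibitem{Sz} S. Stolz, \emph{The level of real projective spaces}, Comment. Math. Helv. 64 (1989).
\end{thebibliography}

\end{document}
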